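\documentclass[11pt, oneside]{amsart}
\usepackage[a4paper, total={6.5in, 8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\lesssim}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\title{Turbulent Instability of Wave Maps on the Einstein Cylinder}
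\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On Minkowski space, a wave map which is small in the critical Sobolev norm stays small for all time. We prove that this is false on $\R\times\Sp^3$, for maps into $\Sp^3$ or $\mathbb{H}^3$. There are smooth data of size $\epsilon$ in $H^{3/2}\times H^{1/2}$ whose solutions reach an amplitude independent of $\epsilon$ within the almost optimal time $\epsilon^{-2-\theta}$. Moreover, a generic corotational wave map, however small initially, either blows up in finite time or has a critical norm which grows almost like $t^{1/2}$ along a sequence of times. The mechanism is a log-periodic cascade, driven by the repeated refocusing of waves at the poles. We obtain it by constructing an orbit of the Minkowski scattering operator which emanates from zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
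\tableofcontents

\section{Introduction}

In this paper we study the long time behaviour of wave maps on the Einstein cylinder $\R\times\Sp^3$ at the scaling-critical regularity. On $\R^{1+3}$, the programme which began with the null form estimates of Klainerman and Machedon \cite{KM93} led to a complete small data theory, through the work of Tataru \cite{Tat01,Tat05}, Tao \cite{Tao01} and Krieger \cite{Kri03}. Data of size $\epsilon\ll1$ in $\dot H^{3/2}\times\dot H^{1/2}$ give a global solution, whose critical norm is $O(\epsilon)$ for all time. For equivariant maps the critical theory goes back to Shatah and Tahvildar-Zadeh \cite{ST94}. Smallness is essential, since large solutions can blow up \cite{Sha88}, and do so stably \cite{DM26}.

It is natural to ask how much of this survives on a curved background. Subcritical local well-posedness was proved by Geba \cite{Geb09} and by Gavrus, Jao and Tataru \cite{GJT21}. Global results for small critical data are known on several backgrounds on which waves disperse; see Lawrie \cite{Law12}, Lawrie--Oh--Shahshahani \cite{LOS18} and D'Ancona--Zhang \cite{DZ16}. The simplest background on which they do not is $\R\times\Sp^3$, where free conformal waves are periodic in time. Taujanskas \cite{Tau23} combined this periodicity with Peter--Weyl theory to obtain null form estimates on the cylinder which are almost as strong as the flat ones. These estimates hold on each bounded time interval, so they leave open whether nonlinear effects accumulate over many periods.

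There are reasons to think that they do. Bizo\'n and Rostworowski \cite{BR11} observed numerically that perturbations of size $\epsilon$ of anti-de Sitter space, which is conformal to half of the cylinder, concentrate in time $\epsilon^{-2}$. Moschidis \cite{Mos23} proved the instability of anti-de Sitter space in a scale-invariant topology for the Einstein--massless Vlasov system, and Kehle and Moschidis \cite{KeM26} established weak turbulence for a model wave equation on Schwarzschild--anti-de Sitter spacetimes. Transfer of energy to high frequencies is also known for the cubic Schr\"odinger equation on $\mathbb{T}^2$ \cite{CKSTT10} and for certain resonant Hamiltonian systems \cite{GG17,BG24}. For wave maps, small data instability can be produced by a time-periodic metric \cite{YGL20}. On a static spacetime there is no such source of energy, and the constant maps minimise a conserved one.

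We prove that constant maps on $\R\times\Sp^3$ are nevertheless unstable in the critical norm, and that so is every other global corotational solution. A wave of very high frequency focuses at the two poles in turn, and each crossing of a focus is described by the nonlinear scattering operator $S$ of Minkowski space. This principle is well known for other equations; see Bahouri--G\'erard \cite{BaG99}, Ibrahim \cite{Ibr04} and Laurent \cite{Lau11} for the quintic wave equation, and Carles \cite{Car03} for the Schr\"odinger equation in a harmonic trap. Our main contribution is to show that \emph{zero is an unstable fixed point of $S$}. As $S$ is tangent to the identity, the instability is purely nonlinear. Scale invariance makes the log-periodic spectra $\xi^{i\alpha}$ eigenvectors of the cubic part of $S$. A symmetrisation, modelled on Boltzmann's $H$-theorem, shows that the eigenvalue has positive real part for suitable $\alpha$. Such spectra therefore grow at all scales simultaneously. They have infinite critical norm, but they can be localised in $\log\xi$ slowly enough for the growth to persist, and quickly enough for the initial norm to be arbitrarily small.

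We do not prove that small data can blow up in finite time. Our solutions reach a fixed amplitude, but it is a small one, and we do not follow them beyond it. Our data are smooth and small in $C^1\times C^0$, but we do not claim that they are small in $H^s\times H^{s-1}$ for any $s>3/2$.

\section{Structure of Paper and Notation}

\subsection{Structure}
Section \ref{sec:results} contains the statements. In Section \ref{sec:setup} we set up the critical Cauchy theory on both spacetimes. We analyse the scattering operator in Section \ref{sec:scattering} and construct its unstable orbit in Section \ref{sec:cascade}. In Section \ref{sec:refocusing} we transplant this orbit to the cylinder, and in Section \ref{sec:proofs} we deduce the main theorems. A lemma on slowly modulated oscillations is proved in Appendix \ref{sec:aux}.

\subsection{Notation}
The target has metric $\d u^2+g(u)^2\d\omega^2$, $\omega\in\Sp^2$. Either $g=\sin$ and $\kappa=1$ (the sphere $\Sp^3$), or $g=\sinh$ and $\kappa=-1$ (hyperbolic space $\mathbb{H}^3$). The spatial metric is $\d r^2+\varrho^2\d\omega^2$, with $\varrho=\sin r$ on $\Sp^3$ and $\varrho=r$ on $\R^3$. A corotational map $(t,r,\omega)\mapsto(u(t,r),\omega)$ is a wave map when
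\[
u_{tt}-u_{rr}-\frac{2\varrho'}{\varrho}u_r+\frac{g(2u)}{\varrho^2}=0 .
\]
We take $u=0$ at the poles, that is, where $\varrho=0$. We call $u$ smooth if the $\R^3$-valued function $u\omega$ is smooth. Set
\[
J^2u=-\frac{(\varrho u)_{rr}}{\varrho}+\frac{2u}{\varrho^2},\qquad P=\partial_t^2+J^2,\qquad F(u)=2u-g(2u)=\frac{4\kappa}{3}u^3+\cdots,
\]
and $N(u)=\varrho^{-2}F(u)$. Then $P$ is the conformal wave operator acting on $u\omega$, and the equation reads
\begin{align}
Pu&=u+N(u) &&\text{on } \R\times\Sp^3, \label{cyl}\\
Pu&=N(u) &&\text{on } \R^{1+3}. \label{flat}
\end{align}
A \emph{free wave} is a solution of $Pu=0$. We write $H^s$ for the completion of the smooth compactly supported functions in the norm $\|u\|_s=\|J^su\|_{L^2(\varrho^2\d r)}$. Up to a constant, this is the norm of $u\omega$ in $H^s(\Sp^3)$ or $\dot H^s(\R^3)$. The critical space is $\cH=H^{3/2}\times H^{1/2}$, and $u[t]=(u(t),u_t(t))$. We write $f\la h$ for $f\leq Ch$, $f\simeq h$ for $f\la h\la f$, and $\langle x\rangle=(1+x^2)^{1/2}$.

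\section{Main Results}\label{sec:results}

All of the results hold for both targets. Equation \eqref{cyl} is locally well-posed in $\cH$ by Proposition \ref{prop:local}, and blow-up in finite time means that the maximal forward time of existence is finite.

\begin{theorem}[Instability of Constant Maps]\label{thm:vacuum}
For every $\theta>0$ there is $\delta>0$ with the following property. For all sufficiently small $\epsilon>0$ there is a smooth solution of \eqref{cyl} on an interval $[0,T]$, with $T\leq\epsilon^{-2-\theta}$, such that
\[
\|u[0]\|_{\cH}+\|u[0]\|_{C^1\times C^0}\leq\epsilon\qquad\text{and}\qquad\|u(T)\|_{L^\infty}\geq\delta .
\]
Conversely, there is $c>0$ such that, for small $\epsilon$, every solution with $\|u[0]\|_\cH\leq\epsilon$ exists and satisfies $\|u(t)\|_{L^\infty}+\|u[t]\|_\cH\la\epsilon$ for $0\leq t\leq c\epsilon^{-2}$.
\end{theorem}

\begin{remark}
Composition with a totally geodesic immersion preserves wave maps. Constant maps are therefore also unstable when the target is any round sphere or hyperbolic manifold of dimension at least three. The same holds for any compact connected non-abelian Lie group with a bi-invariant metric.
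\end{remark}

\begin{theorem}[Norm Inflation near Every Solution]\label{thm:inflation}
For every $\theta\in(0,\frac12)$ there are $c,\delta>0$ with the following property. Let $v$ be any smooth solution of \eqref{cyl} on $[0,T]$, where $T=(K+\frac12)\pi$ for an integer $K\geq1$. Suppose that $c\epsilon T^{1/2-\theta}\geq1$. Then there is a smooth solution $u$ on $[0,T]$ with
\[
\|u[0]-v[0]\|_\cH\leq\epsilon\qquad\text{and}\qquad\|u[T]\|_\cH\geq c\,\epsilon\,T^{1/2-\theta}.
\]
Given $r_*>0$, we may also arrange that $|u(T,r)|>\delta$ for some $r<r_*$.
\end{theorem}

\begin{theorem}[Generic Blow-up in Finite or Infinite Time]\label{thm:generic}
There are $\delta>0$ and a dense $G_\delta$ set of data in $\cH$ for which the solution of \eqref{cyl} either blows up in finite time, or is global in the future and has both of the following properties:
\begin{enumerate}
\item $\limsup_{t\to\infty}t^{-a}\|u[t]\|_\cH=\infty$ for every $a<\frac12$;
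\item there are $t_j\to\infty$ and $r_j\to0$ with $|u(t_j,r_j)-u(t_j,0)|>\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, the data with bounded global orbits form a meagre subset of every ball in $\cH$, however small. Genericity is meant within the corotational class.
\end{remark}

These theorems rest on a statement about Minkowski space. The scattering operator $S$ of \eqref{flat} sends the free wave which a small solution approaches as $t\to-\infty$ to the one which it approaches as $t\to+\infty$. In Section \ref{sec:scattering} we describe free waves by their spectra $z$, and introduce a norm $\|z\|_Y$ which dominates the critical norm.

\begin{theorem}[Unstable Orbit of the Scattering Operator]\label{thm:orbit}
For every $\gamma>0$ there is a sequence $(z_k)_{k\geq0}$ of non-zero spectra in the domain of $S$ such that
\[
S(z_{k+1})=z_k\qquad\text{and}\qquad\|z_k\|_Y\la_\gamma\langle k\rangle^{-1/2+\gamma}.
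\]
\end{theorem}

\section{Setup on $\R^{1+3}$ and $\R\times\Sp^3$}\label{sec:setup}

\subsection{Linear estimates}
Let $q(u)=\|u_r\|_{L^2(\d r)}$, where the measure is $\d r$ and not $\varrho^2\d r$. We have
\[
\|u\|_1^2=\int\big((\varrho u)_r^2+2u^2\big)\,\d r .
\]
For $u$ vanishing at the poles, the Cauchy--Schwarz inequality and Hardy's inequalities in one and three dimensions give
\begin{equation}\label{hardy}
|u|\la\varrho^{1/2}q(u),\qquad\|u/\varrho\|_{L^2(\d r)}\la q(u),\qquad q(u)\la\|u\|_2 .
\end{equation}
Let $X(I)$ be the space of $u$ with $u[\cdot]\in C(I;\cH)$ and
\[
\|u\|_{X(I)}=\sup_{t\in I}\|u[t]\|_\cH+\|q(u)\|_{L^2(I)}<\infty .
\]
On $\R^{1+3}$ the operator $J$ is diagonalised by the Hankel transform with kernel
\[
j(x)=\frac{\sin x}{x^2}-\frac{\cos x}{x},\qquad|j(x)|\la\min(x,x^{-1}),\qquad|j'(x)|\la\langle x\rangle^{-1}.
\]
Thus the free waves with data in $\cH$ are exactly the functions
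\begin{equation}\label{E}
\cE z(t,r)=2\Re\int_0^\infty\e^{i\xi t}j(\xi r)\,z(\log\xi)\,\frac{\d\xi}{\xi},\qquad z\in L^2(\R;\mathbb{C}),
\end{equation}
and $\|\cE z[t]\|_\cH$ is a constant multiple of $\|z\|_{L^2}$. We call $z$ the \emph{spectrum}, and write $\sigma=\log\xi$ for its argument.

\begin{lemma}\label{lem:linear}
On both spacetimes $\|u\|_{L^\infty}\la\|u\|_{3/2}$, and for $t_0\in I$
\[
\|u\|_{X(I)}\la\|u[t_0]\|_\cH+\|Pu\|_{L^1(I;H^{1/2})}.
\]
Here $I$ is any interval on $\R^{1+3}$, and any interval of length at most $2\pi$ on $\R\times\Sp^3$.
\end{lemma}

\begin{proof}
By Duhamel's formula it is enough to consider free waves. On $\R^{1+3}$ the $L^\infty$ bound follows from \eqref{E}, since $j\in L^2(\d x/x)$. Plancherel's theorem in $t$ gives $\int q(\cE z)^2\d t=4\pi\|j'\|_{L^2(0,\infty)}^2\|z\|_{L^2}^2$.

On $\Sp^3$ consider the characters of $\mathrm{SU}(2)$,
\[
\chi_m(r)=\frac{\sin mr}{\sin r}=\sum_l\e^{ilr},\qquad l=1-m,\,3-m,\,\dots,\,m-1 .
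\]
The functions $e_m=m^{-1}\chi_m'$, $m\geq2$, form an orthogonal basis of $H^0$, with $Je_m=me_m$ and $\|e_m\|_0\simeq1$. The two formulae for $\chi_m$ give $|e_m|\la\min(m^2\varrho,\varrho^{-1})$ and $q(e_m)^2\la m^3$. The first bound implies $\sum m^{-3}e_m^2\la1$, which is the $L^\infty$ estimate. For $u=\Re\sum c_m\e^{imt}e_m$, the second bound and orthogonality in $t$ give
\[
\int_0^{2\pi}q(u)^2\,\d t\la\sum m^3|c_m|^2\simeq\|u[0]\|_\cH^2 .\qedhere
\]
\end{proof}

\subsection{The Cauchy problem}

\begin{lemma}\label{lem:nonlinear}
If $\|u\|_{3/2},\|v\|_{3/2}\leq M$, then on both spacetimes
\begin{align}
\|\varrho^{-2}F'(u)\psi\|_{s-1}&\la_M q(u)^2\|\psi\|_s,\qquad1\leq s\leq2,\label{potential}\\
\|N(u)-N(v)\|_{1/2}&\la_M\big(q(u)^2+q(v)^2\big)\|u-v\|_{3/2}.\label{lipschitz}
\end{align}
\end{lemma}

\begin{proof}
Let $V=\varrho^{-2}F'(u)$. Since $u$ is bounded, $|F'(u)|\la u^2$ and $|F''(u)|\la|u|$. By \eqref{hardy},
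\[
|\varrho V|\la q(u)^2,\qquad|(\varrho V)_r|\la q(u)\varrho^{-1/2}|u_r|+q(u)^2\varrho^{-1}.
\]
The first bound gives $\|V\psi\|_0\la q(u)^2\|\psi\|_1$. The two together, with \eqref{hardy} applied to $\psi$, give $\|V\psi\|_1\la q(u)^2q(\psi)\la q(u)^2\|\psi\|_2$. Interpolation yields \eqref{potential}. Integrating $F'$ along the segment from $v$ to $u$ yields \eqref{lipschitz}.
\end{proof}

\begin{proposition}\label{prop:local}
For data in $\cH$, equation \eqref{cyl} has a unique maximal solution lying in $X$ on compact time intervals. It is smooth if the data are smooth. Moreover, suppose that $\|v\|_{X([0,T])}\leq M$ and that
\[
\eta=\|u[0]-v[0]\|_\cH+\|Pv-v-N(v)\|_{L^1([0,T];H^{1/2})}
\]
is sufficiently small in terms of $M$ and $T$. Then the solution $u$ with data $u[0]$ exists on $[0,T]$, and $\|u-v\|_{X([0,T])}\leq C(M,T)\eta$.
\end{proposition}

\begin{proof}
Existence and uniqueness follow from Lemmas \ref{lem:linear} and \ref{lem:nonlinear} by contraction, on a short interval on which the free solution has $q$ small in $L^2$. For the last statement, on a subinterval $I=[t_0,t_1]$ of length at most $1$ the difference $\psi=u-v$ satisfies
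\[
\|\psi\|_{X(I)}\la_M\|\psi[t_0]\|_\cH+\eta+\big(|I|+\|q(v)\|_{L^2(I)}^2+\|\psi\|_{X(I)}^2\big)\|\psi\|_{X(I)},
\]
as long as $\|\psi\|_{X(I)}\leq1$. Divide $[0,T]$ into $O_{M,T}(1)$ intervals on which $|I|+\|q(v)\|^2_{L^2(I)}$ is small, and solve for $\psi$ by contraction on each in turn.

For smooth data we must show that the classical solution continues as long as its $X$ norm is finite. Both $u$ and $u_t$ solve linear equations with potentials of the form covered by \eqref{potential}. The case $s=2$ and Gr\"onwall's inequality bound $u$ and $u_t$ in $H^2$, and $u_{tt}$ in $H^1\subset L^6(\Sp^3)$. By \eqref{hardy}, $|N(u)|\la\varrho^{-1/2}\in L^4(\Sp^3)$. The equation now bounds $u\omega$ in $W^{2,4}(\Sp^3)\subset C^1(\Sp^3)$. Hence all first derivatives of the map are bounded, and the classical continuation criterion applies.
\end{proof}

\section{The Scattering Operator on $\R^{1+3}$}\label{sec:scattering}

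Let $\cG f$ be the solution of $Pu=r^{-2}f$ which vanishes as $t\to-\infty$. By Duhamel's formula and Hankel inversion, it approaches $\cE(\cR f)$ as $t\to+\infty$, where
\begin{equation}\label{R}
\cR f(\log\xi)=\frac{\xi^2}{\pi i}\int_0^\infty\!\!\int_\R\e^{-i\xi t}j(\xi r)f(t,r)\,\d t\,\d r .
\end{equation}
For $z$ in a small ball of $L^2$, Lemmas \ref{lem:linear} and \ref{lem:nonlinear} show that the Picard iterates for
\begin{equation}\label{picard}
u=\cE z+\cG F(u)
\end{equation}
converge in $X(\R)$. The scattering operator is defined on this ball by $S(z)=z+\cR F(u)$.

\subsection{Locality in scale}
We need estimates for $S$ which depend only on the size of $z$ at each individual scale. For spectra $z$ and spacetime functions $u$ define
\[
[z](\sigma)=\|z\|_{L^2(\sigma-1,\sigma+1)},\qquad[u](\sigma)^2=\frac1r\int_\R\big(u^2+r^2u_t^2\big)(t,r)\,\d t\quad\text{at } r=\e^{-\sigma}.
\]
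The second quantity is the norm of $u(r\,\cdot,r)$ in the algebra $H^1(\R)$, so
\begin{equation}\label{algebra}
[uv]\la[u][v].
\end{equation}
Put $\|z\|_Y=\int[z]\,\d\sigma$. This norm dominates $\|z\|_{L^1}$, $\|z\|_{L^2}$ and $\sup[z]$.

\begin{lemma}\label{lem:locality}
Let $\mathsf{k}(\sigma)=\e^{-|\sigma|/2}$. Then
\[
[\cE z]\la\mathsf{k}*[z],\qquad[\cG f]\la\mathsf{k}*[f],\qquad[\cR f]\la\mathsf{k}*[f].
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem in $t$,
\[
[\cE z](\sigma)^2=4\pi\int x^{-1}\langle x\rangle^2j(x)^2\,|z(\sigma')|^2\,\d\sigma',\qquad x=\e^{\sigma'-\sigma}.
\]
The weight is $O(\min(x,x^{-1}))$, which gives the first estimate. Similarly, \eqref{R} and the inequalities of Minkowski and Plancherel give
\[
[\cR f](\sigma)\la\int x^{3/2}\langle x\rangle^{-1}\min(x,x^{-1})\,[f](\sigma')\,\d\sigma',\qquad x=\e^{\sigma-\sigma'},
\]
which is the third.

Kirchhoff's formula, applied to $u\omega$, gives $\cG f(t,r)=\iint G(t-t',r,r')f(t',r')\,\d t'\,\d r'$, where
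\[
G(t,r,r')=\frac{r^2+r'^2-t^2}{4r^2r'^2}\quad\text{for }|r-r'|<t<r+r',
\]
and $G=0$ otherwise. Let $a=\max(r,r')$ and $b=\min(r,r')$. As a function of $t$, $G$ is supported in an interval of length $2b$. Its supremum and its total variation are $O(1/ab)$, and its integral is $b/3a^2$. Its Fourier transform in $t$ therefore satisfies
\[
|\hat G(\xi,r,r')|\la\min\Big(\frac{b}{a^2}+\frac{|\xi|b}{a},\ \frac1{|\xi|ab}\Big)\la\frac{b}{a^2}\frac{\langle\xi a\rangle}{\langle\xi b\rangle^2}.
\]
Considering $r<r'$ and $r>r'$ separately, and using $\langle\xi a\rangle\leq(a/b)\langle\xi b\rangle$ in the latter case, we find
\[
r'\,|\hat G|\,\frac{\langle\xi r\rangle}{\langle\xi r'\rangle}\Big(\frac{r'}{r}\Big)^{1/2}\la\Big(\frac ba\Big)^{1/2}.
\]
Integration against $\d r'/r'$ gives the second estimate.
\end{proof}

Call a weight $w>0$ \emph{$\theta$-slow} if $w(\sigma)\leq\e^{\theta|\sigma-\sigma'|}w(\sigma')$ for all $\sigma,\sigma'$. If $\theta\leq\frac14$, then $\mathsf{k}*w\leq8w$. Summing over unit intervals in $\sigma$, we can therefore extend $\cE$, $\cG$ and $\cR$ to inputs whose local norms are bounded by such a weight.

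Expand \eqref{picard} in powers of $z$. Put $u_1=\cE z$. For odd $d\geq3$ let $f_d$ be the part of degree $d$ of $F(u_1+u_3+\cdots)$, and put $u_d=\cG f_d$ and $S_d(z)=\cR f_d$. Then $S_d$ is the diagonal of a symmetric real $d$-linear operator. By scale invariance it commutes with translations in $\sigma$. By \eqref{algebra} and Lemma \ref{lem:locality},
\begin{equation}\label{multilinear}
[S_d(z_1,\dots,z_d)]\la_d w_1\cdots w_d\qquad\text{if }[z_i]\leq w_i\text{ and each $w_i$ is $\tfrac1{4d}$-slow.}
\end{equation}

\begin{proposition}\label{prop:S}
Let $z,z'$ be sufficiently small in $L^2$, and let $a=\max(\sup[z],\sup[z'])$.
\begin{enumerate}
\item There is an absolute constant $C_0$ such that $\|S(z)-S(z')\|_Y\leq(1+C_0a^2)\|z-z'\|_Y$.
\item If $D\geq3$ is odd and $[z]\leq w\leq1$ for a $\frac1{4D}$-slow weight $w$, then
\[
\Big[S(z)-z-\sum_{3\leq d<D}S_d(z)\Big]\la_Dw^D .
\]
\end{enumerate}
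\end{proposition}

\begin{proof}
By \eqref{algebra} and Lemma \ref{lem:locality}, the Picard iterates $u^{(l)}$ for \eqref{picard} also converge in the norm $\sup[u]$, and are $O(a)$ in this norm. The differences $\psi^{(l)}$ between the iterates for $z$ and $z'$ satisfy
\[
[\psi^{(l+1)}]\la\mathsf{k}*[z-z']+a^2\,\mathsf{k}*[\psi^{(l)}].
\]
As $a$ is small, $\int[u-u']\,\d\sigma\la\|z-z'\|_Y$. Since $[F(u)-F(u')]\la a^2[u-u']$, we obtain (1).

Taking $z'=0$, the same recursion gives $[u]\la w$. Suppose that $[u-\sum_{d<D'}u_d]\la w^{D'}$ for some odd $D'<D$. As $F$ is entire and $w\leq1$, \eqref{algebra} gives $[F(u)-\sum_{d<D'+2}f_d]\la w^{D'+2}$. Applying $\cG$ continues the induction, and applying $\cR$ at the last step gives (2).
\end{proof}

\subsection{The cubic term}
Define
\[
W(\xi_1,\dots,\xi_4)=\int_0^\infty\prod_{i=1}^4j(\xi_ir)\,\d r .
\]
For $x,y\in(0,1)$ put $\ell(x)=x(1-x)$ and
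\[
\d\mu(x,y)=\frac{W(x,1-x,y,1-y)}{\ell(x)\ell(y)}\,\d x\,\d y .
\]

\begin{lemma}\label{lem:W}
We have $W\geq0$, and $W=0$ if one argument equals the sum of the other three. The function $W(x,1-x,y,1-y)$ is positive near the diagonal $x=y$, and is $O\big((\ell(x)\ell(y))^{1/4}\big)$. In particular $\mu$ is a finite positive measure.
\end{lemma}

\begin{proof}
The uniform probability measure $\nu_\xi$ on the sphere of radius $\xi$ in $\R^5$ has Fourier transform $3j(\xi r)/\xi r$. Hence $W$ is a positive multiple of $\xi_1\xi_2\xi_3\xi_4\,(\nu_{\xi_1}*\dots*\nu_{\xi_4})(0)$. This convolution is a continuous non-negative function, since its Fourier transform is integrable. It vanishes near $0$ if one radius exceeds the sum of the others. The first assertion follows because $W$ is continuous.

On the diagonal the integrand defining $W$ is a square, which gives positivity. For the upper bound we may assume that $x,y\leq\frac12$. We then use $|j(xr)|\la(xr)^{1/4}$ and $|j((1-x)r)|\la\langle r\rangle^{-1}$, and likewise for $y$.
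\end{proof}

\begin{proposition}\label{prop:cubic}
We have $S_3(z)=B(z,z,\bar z)$, where $B$ is the complex trilinear operator
\begin{equation}\label{B}
\begin{split}
B(z_1,z_2,z_3)(\sigma)=-8i\kappa\iint y^2\,&z_1\Big(\sigma+\log\frac xy\Big)\,z_2\Big(\sigma+\log\frac{1-x}y\Big)\\
&\times z_3\Big(\sigma+\log\frac{1-y}y\Big)\,\d\mu(x,y).
\end{split}
\end{equation}
Consequently $S_3(\e^{i\alpha\sigma})=\Gamma(\alpha)\e^{i\alpha\sigma}$ for $\alpha\in\R$, and there is $\alpha\neq0$ with $\Re\Gamma(\alpha)>0$.
\end{proposition}

\begin{proof}
First let $z\in C_c^\infty$. Write $\cE z=\varphi+\bar\varphi$, where $\varphi$ is the integral in \eqref{E}, so that $S_3(z)=\frac{4\kappa}3\cR((\varphi+\bar\varphi)^3)$. In \eqref{R} the $t$ integral imposes a linear relation on the four frequencies, and the $r$ integral produces $W$. The term $\bar\varphi^3$ has no positive frequencies. The terms $\varphi^3$ and $\varphi\bar\varphi^2$ contribute nothing, by Lemma \ref{lem:W}. The remaining term $3\varphi^2\bar\varphi$ gives
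\[
S_3(z)(\log\xi)=-8i\kappa\,\xi^2\iint W(\xi_1,\xi_2,\xi_3,\xi)\,z(\log\xi_1)\,z(\log\xi_2)\,\bar z(\log\xi_3)\,\frac{\d\xi_1\,\d\xi_2}{\xi_1\xi_2\xi_3},
\]
where $\xi_3=\xi_1+\xi_2-\xi>0$. Since $W$ is homogeneous of degree $-1$, the substitution $\xi_1=\xi x/y$, $\xi_2=\xi(1-x)/y$ gives \eqref{B}. By polarisation $B$ satisfies \eqref{multilinear}, and it extends to the same inputs as $S_3$. Formula \eqref{B} remains valid for bounded smooth inputs, by cutting off and dominated convergence. Therefore
\[
\Gamma(\alpha)=-8i\kappa\iint y^2\Big(\frac{\ell(x)}{\ell(y)}\Big)^{i\alpha}\d\mu .
\]
The symmetry $y\mapsto1-y$ of $\mu$ allows us to replace $y^2$ by $\frac12-\ell(y)$. The symmetry $x\leftrightarrow y$ then gives
\[
\Re\Gamma(\alpha)=4\kappa\iint\big(\ell(x)-\ell(y)\big)\sin\Big(\alpha\log\frac{\ell(x)}{\ell(y)}\Big)\d\mu .
\]
This vanishes at $\alpha=0$. By Lemma \ref{lem:W} we may differentiate under the integral, and
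\[
\kappa\,\frac{\d}{\d\alpha}\Re\Gamma(\alpha)\Big|_{\alpha=0}=4\iint\big(\ell(x)-\ell(y)\big)\big(\log\ell(x)-\log\ell(y)\big)\,\d\mu>0 .
\]
So any sufficiently small $\alpha$ with $\kappa\alpha>0$ will do.
\end{proof}

\section{Proof of Theorem \ref{thm:orbit}}\label{sec:cascade}

Fix $\alpha$ as in Proposition \ref{prop:cubic}, and define $c_0>0$ and $\beta\in\R$ by $c_0^2\,\Gamma(\alpha)=\frac12-i\beta$. We may assume that $\gamma=1/2n$ for an integer $n\geq2$. We look for spectra $z(\tau)$, defined for large $\tau$, which make
\[
\cD(z)(\tau)=z(\tau-1)-S(z(\tau))
\]
vanish. The leading term will be
\begin{equation}\label{leading}
z^0(\tau,\sigma)=c_0\,\e^{i\alpha\sigma}\zeta^{-1/2+i\beta},\qquad\zeta=\tau+\sigma^{2n},
\end{equation}
which solves $-\partial_\tau z^0=\Gamma(\alpha)|z^0|^2z^0$ for each $\sigma$. It has height $\tau^{-1/2}$ and width $\tau^\gamma$. As $\tau\to\infty$ it thus becomes both small in $Y$ and slowly modulated.

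\subsection{An approximate orbit}
We say that the monomial
\begin{equation}\label{monomial}
\e^{im\alpha\sigma}b(\tau,\sigma),\qquad b=\sigma^p\zeta^{-\nu}(\log\zeta)^h,\qquad m\in\mathbb{Z},\quad p,h\in\mathbb{N}_0,\quad\nu\in\mathbb{C},
\end{equation}
has \emph{order} $\Re\nu-\gamma p$. Let $\cP^a$ be the complex span of the monomials of order at least $a$. It is closed under conjugation, and its elements are $O(\zeta^{-a'})$ for every $a'<a$. Orders add under multiplication. Applying $\partial_\tau$ to $b$ raises the order by $1$, and applying $\partial_\sigma$ to $b$ raises it by $\gamma$.

Fix $A>0$. Call $f(\tau,\sigma)$ \emph{negligible} if $[f(\tau)]\la\zeta^{-A}$ for all large $\tau$. Let $\cA^a$ consist of the sums of an element of $\cP^a$ and a negligible function.

\begin{proposition}\label{prop:formal}
For every $A$ there is $z^A\in z^0+\cP^{1/2+\gamma}$ such that $\cD(z^A)$ is negligible.
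\end{proposition}

\begin{proof}
Let $z\in z^0+\cP^{1/2+\gamma}$. For large $\tau$ we have
\begin{equation}\label{size}
[z(\tau)]\leq2c_0\zeta^{-1/2},\qquad\|z(\tau)\|_Y\simeq\tau^{-1/2+\gamma},
\end{equation}
and the weight $\zeta^{-1/2}$ is $n\tau^{-\gamma}$-slow. Fix an odd $D>\max(2A,3)$. By Proposition \ref{prop:S}(2), we may replace $S(z)$ by $z+\sum_{3\leq d<D}S_d(z)$ in $\cD(z)$ at the cost of a negligible error.

Each $S_d(z)$ is a finite sum of complex multilinear operators applied to $z$ and $\bar z$. These operators commute with translations and satisfy \eqref{multilinear}. By Lemma \ref{lem:aux} they map $\cP^{a_1}\times\dots\times\cP^{a_d}$ into $\cA^{a_1+\dots+a_d}$. Moreover, up to terms whose order is higher by $\gamma$, they act on monomials as multiplication followed by a constant depending only on the indices $m$. Write $B^0$ for this leading part of $B$. Finally, Taylor's formula gives $f(\tau-1)-f(\tau)+\partial_\tau f\in\cA^{a+2}$ for $f\in\cP^a$.

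Since $B^0(z^0,z^0,\bar z^0)=\Gamma(\alpha)|z^0|^2z^0$, it follows that $\cD(z^0)\in\cA^{3/2+\gamma}$. Suppose inductively that $\cD(z)$ equals some $\rho\in\cP^{a+1}$ up to a negligible error, where $a\geq\frac12+\gamma$. For $f\in\cP^a$, the same facts give
\[
\cD(z+f)\in\rho-\partial_\tau f-2B^0(f,z^0,\bar z^0)-B^0(z^0,z^0,\bar f)+\cA^{a+1+\gamma}.
\]
We choose $f$ to cancel the explicit terms. Write
\[
f=\e^{i\alpha\sigma}\zeta^{i\beta}\sum_{|m|\leq m_0}\e^{im\alpha\sigma}f_m,\qquad\rho=\e^{i\alpha\sigma}\zeta^{i\beta}\sum_{|m|\leq m_0}\e^{im\alpha\sigma}\rho_m ,
\]
and use $x=\log\zeta$ in place of $\tau$ at fixed $\sigma$. The equation to be solved becomes
\[
\partial_xf_m+a_mf_m+a'_m\overline{f_{-m}}=\zeta\rho_m,\qquad|m|\leq m_0,
\]
with complex constants $a_m,a_m'$. Together with its conjugate, this is a finite linear system with constant coefficients. Its right-hand side is a sum of terms $\sigma^p\e^{-\nu x}x^h$ with $\Re\nu-\gamma p\geq a$. Such a system has a particular solution of the same form, with exponents $\nu$ and $\bar\nu$ and possibly larger $h$. This gives $f\in\cP^a$ with $\cD(z+f)\in\cA^{a+1+\gamma}$. After finitely many steps the order exceeds $A$.
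\end{proof}

\subsection{An exact orbit}
Put $C_1=9c_0^2C_0$, $L=C_1+1$ and $A=L+2$. Note that $C_1$ was fixed before $A$. Let $\mathcal{B}_\tau$ be the closed ball in $Y$ with centre $z^A(\tau)$ and radius $\tau^{-L}$. By \eqref{size} and Proposition \ref{prop:formal}, there is $\tau_0$ such that the following hold for all integers $\tau\geq\tau_0$:
\begin{itemize}
\item the elements $z$ of $\mathcal{B}_\tau$ are non-zero, are small in $L^2$, and satisfy $\sup[z]\leq3c_0\tau^{-1/2}$;
\item $\|\cD(z^A)(\tau)\|_Y\leq\tau^{-L-1}$, because $\int\zeta^{-A}\d\sigma\la\tau^{-A+\gamma}$.
\end{itemize}
By Proposition \ref{prop:S}(1), $S$ has Lipschitz constant at most $1+C_1/\tau$ on $\mathcal{B}_\tau$. Since
\[
(1+C_1/\tau)\tau^{-L}+\tau^{-L-1}=(1+L/\tau)\tau^{-L}\leq(\tau-1)^{-L},
\]
it maps $\mathcal{B}_\tau$ into $\mathcal{B}_{\tau-1}$. For fixed $\tau$, the sets $S^{K-\tau}(\mathcal{B}_K)\subset\mathcal{B}_\tau$ therefore decrease as $K\to\infty$. Their diameters are at most $2K^{-L}(K/\tau)^{C_1}$, which tends to zero. Their closures thus have a unique common point $z(\tau)$, and $S(z(\tau+1))=z(\tau)$ by continuity. The sequence $z_k=z(\tau_0+k)$ has the required properties. \qed

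\section{Refocusing on $\R\times\Sp^3$}\label{sec:refocusing}

We now realise a finite piece of the orbit on the cylinder, at a very small scale and on top of an arbitrary smooth solution.

\begin{proposition}\label{prop:bubble}
For every $\gamma>0$ there are $C_2,\delta>0$ with the following property. Let $v$ be a smooth solution of \eqref{cyl} on $[0,T]$, where $T=(K+\frac12)\pi$ and $K\geq1$. Then there are smooth solutions $v+\psi_l$ on $[0,T]$ and radii $r_l\to0$ such that $\psi_l[0]$ and $\psi_l[T]$ tend to zero weakly in $\cH$, and
\[
\|\psi_l[0]\|_\cH+\|\psi_l[0]\|_{C^1\times C^0}\leq C_2T^{-1/2+\gamma},\qquad|\psi_l(T,r_l)|\geq2\delta .
\]
\end{proposition}

For the proof, take $z_k$ from Theorem \ref{thm:orbit}, and let $U_k\in X(\R)$ be the solution of \eqref{picard} with $z=z_k$. Time translation multiplies spectra by $\e^{i\xi t_0}$, so it commutes with $S$ and preserves the $Y$ norm. As $U_0\not\equiv0$, we may therefore assume that $U_0(0,r_0)\neq0$ for some $r_0>0$. Set $3\delta=|U_0(0,r_0)|$.

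The construction uses three parameters, chosen in this order: $\eta$ small, $R$ large, and $\lambda\to\infty$.

\subsection{Compactly supported approximations}
For real $\phi\in C_c^\infty(\R)$, the function
\[
\Phi\phi(t,r)=\partial_r\,\frac{\phi(t+r)-\phi(t-r)}{r}
\]
is a free wave on $\R^{1+3}$, with spectrum $z(\log\xi)=\xi^3\hat\phi(\xi)/\pi i$. In particular $\|\phi''\|_{L^\infty}\la\|z\|_Y$. Such spectra are dense in $Y$, because $C_c^\infty$ is dense in the Schwartz space. Conversely, every free wave with smooth compactly supported data $(u_0,u_1)$ has this form. Indeed, write $u_i=p_i'$ with $p_i\in C_c^\infty(\R)$ even, and take $2\phi(s)=sp_0(s)+\int_{-\infty}^ss'p_1(s')\,\d s'$.

Choose $\phi_K$ whose spectrum is close to $z_K$ in $Y$. For $0\leq k\leq K$ choose a smooth function $h_k$, compactly supported in spacetime, which is close to $N(U_k)$ in $L^1H^{1/2}$. For $k=K,\dots,0$ in turn, define $V_k$ and $\phi_{k-1}\in C_c^\infty(\R)$ by
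\[
PV_k=h_k,\qquad V_k=\Phi\phi_k\ \text{ for }t\ll0,\qquad V_k=\Phi\phi_{k-1}\ \text{ for }t\gg0 .
\]
Since $S(z_k)=z_{k-1}$ for $k\geq1$, Lemmas \ref{lem:linear} and \ref{lem:nonlinear} show that sufficiently good choices give
\begin{equation}\label{approx}
\|V_k-U_k\|_{X(\R)}+\|PV_k-N(V_k)\|_{L^1H^{1/2}}\leq\eta,\qquad0\leq k\leq K .
\end{equation}
Take $R\geq1$ so large that all $\phi_k$ are supported in $[-R/2,R/2]$ and all $h_k$ in $\{|t|<R\}$.

\subsection{The approximate solution}
On the cylinder put
\[
\Phi^\lambda\phi(t,r)=\partial_r\,\frac{\phi^\lambda(t+r)-\phi^\lambda(t-r)}{\sin r},\qquad\phi^\lambda(s)=\lambda^{-2}\sum_{l\in\mathbb{Z}}\phi\big(\lambda(s+2\pi l)\big).
\]
Expanding $\phi^\lambda$ in a Fourier series gives
\[
\Phi^\lambda\phi=\frac{i}{\pi\lambda^3}\sum_{m\in\mathbb{Z}}\hat\phi(m/\lambda)\,\e^{imt}\chi_m'(r).
\]
So $\Phi^\lambda\phi$ is a smooth free wave, invariant under $(t,r)\mapsto(t+\pi,\pi-r)$. Its squared Sobolev norms are Riemann sums, and we obtain
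\begin{equation}\label{riemann}
\limsup_{\lambda\to\infty}\|\Phi^\lambda\phi[t]\|_\cH\la\|\Phi\phi[0]\|_\cH,\qquad\|\Phi^\lambda\phi[t]\|_{H^1\times H^0}\la_\phi\lambda^{-1/2}.
\end{equation}
Now let $\phi$ be one of the $\phi_k$. For $R/\lambda\leq|t|\leq\pi/2$, the function $\partial_r\Phi^\lambda\phi(t)$ is supported where $\big|r-|t|\big|\la_\phi\lambda^{-1}$ and $\sin r\simeq|t|$, and it is $O_\phi(|t|^{-1})$ there. Hence
\begin{equation}\label{tail}
\int_{R/\lambda\leq|t|\leq\pi/2}q(\Phi^\lambda\phi)^2\,\d t\la_\phi R^{-1}.
\end{equation}
For $|t|\leq2R$, the function $\Phi^\lambda\phi(t/\lambda,r/\lambda)$ is supported in $r\leq3R$ and converges smoothly to $\Phi\phi$.

Let $t_k=T-k\pi$, so that $t_K=\pi/2$ and $t_0=T$. Let $\chi$ be a smooth cutoff which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $t\in[0,T]$ with $|t-t_k|\leq\pi/2$, write $t'=t-t_k$. Write $r'=r$ for even $k$, and $r'=\pi-r$ for odd $k$. Define
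\[
b(t,r)=\chi(\lambda t'/R)\,V_k(\lambda t',\lambda r')+\big(1-\chi(\lambda t'/R)\big)\times
\begin{cases}\Phi^\lambda\phi_k(t',r'),&t'<0,\\ \Phi^\lambda\phi_{k-1}(t',r'),&t'>0.\end{cases}
\]
By the invariance of $\Phi^\lambda\phi$, these pieces fit together to form a smooth function on $[0,T]\times\Sp^3$.

\subsection{Error estimates}
Consider first a window $|t'|\leq2R/\lambda$. In the variables $(\lambda t',\lambda r')$, the functions $b$ and $\lambda^{-2}(Pb-N(b))$ have fixed compact support. They converge smoothly to the Minkowski quantities $V_k$ and $PV_k-N(V_k)$. For functions supported near a pole and $0\leq s\leq2$, the $H^s$ norm on $\Sp^3$ is bounded by a constant times the $H^s$ norm on $\R^3$. The Minkowski norms of a solution in $X$ and of a source in $L^1H^{1/2}$ are scale invariant. So \eqref{approx} controls $b$ and $Pb-N(b)$ on the windows.

Outside the windows $Pb=0$, and $N(b)$ is controlled by \eqref{lipschitz}, \eqref{riemann} and \eqref{tail}. Altogether, on $[0,T]$,
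\begin{equation}\label{error}
\limsup_{\lambda\to\infty}\|b\|_X\leq C_K,\qquad\limsup_{\lambda\to\infty}\|Pb-N(b)\|_{L^1H^{1/2}}\leq C_K\eta,
\end{equation}
provided that $R$ is large in terms of $\eta$ and the $\phi_k$. Here $C_K$ does not depend on $\eta\leq1$. By scaling and \eqref{riemann}, we also have
\begin{equation}\label{energy}
\sup_{0\leq t\leq T}\|b[t]\|_{H^1\times H^0}\to0\qquad\text{as }\lambda\to\infty .
\end{equation}

It remains to estimate the interaction $E=N(v+b)-N(v)-N(b)$. The expression $F(v+b)-F(v)-F(b)$ vanishes when $v=0$ or $b=0$. Hence $\varrho E=(v/\varrho)\,b\,\Theta(v,b)$ for a smooth function $\Theta$. Since $v/\varrho$ is smooth and $b$ is bounded,
\[
|\varrho E|\la|b|,\qquad|(\varrho E)_r|\la|b|+|b_r| .
\]
Thus $\|E\|_0\la\|b\|_1$ and $\|E\|_1\la q(b)$, so $\|E\|_{1/2}\la\|b\|_1^{1/2}q(b)^{1/2}$. By \eqref{error} and \eqref{energy}, both $E$ and $b$ tend to zero in $L^1H^{1/2}$.

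We now have
\[
P(v+b)-(v+b)-N(v+b)=\big(Pb-N(b)\big)-b-E .
\]
For small $\eta$ and large $\lambda$, Proposition \ref{prop:local} therefore gives a smooth solution $v+\psi$ of \eqref{cyl} on $[0,T]$ with
\[
\psi[0]=b[0],\qquad\|\psi-b\|_{X([0,T])}\leq C(v,K)\,\eta .
\]

At $t=0$ the function $b$ is supported within $O(R/\lambda)$ of the equator, and $\|b[0]\|_{C^1\times C^0}\la\|\phi_K''\|_{L^\infty}+o(1)$. Together with \eqref{riemann}, this bounds both norms of $\psi[0]$ by an absolute multiple of $\|z_K\|_Y\la T^{-1/2+\gamma}$. At $t=T$ we have $b(T,r_0/\lambda)=V_0(0,r_0)$. By \eqref{approx} and the $L^\infty$ bound of Lemma \ref{lem:linear}, $|\psi(T,r_0/\lambda)|\geq2\delta$ for small $\eta$.

Finally, take $\eta_l\to0$, with $R_l$ and then $\lambda_l$ sufficiently large, and put $r_l=r_0/\lambda_l$. The sequences $\psi_l[0]$ and $\psi_l[T]$ are bounded in $\cH$, and tend to zero in $H^1\times H^0$ by \eqref{energy}. They therefore tend to zero weakly in $\cH$. This proves Proposition \ref{prop:bubble}. \qed

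\section{Proof of the Main Theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:vacuum}}
Choose $\gamma\in(0,\frac12)$ with $(\frac12-\gamma)^{-1}<2+\theta$. Apply Proposition \ref{prop:bubble} with $v=0$ and with the least admissible $T$ for which $C_2T^{-1/2+\gamma}\leq\epsilon$. For small $\epsilon$ we have $T\leq\epsilon^{-2-\theta}$, which gives the first statement.

For the second, let $J_0=(J^2-1)^{1/2}$. Since $J\geq2$, replacing $J$ by $J_0$ gives an equivalent Hilbert norm on $\cH$. This norm is conserved by the linear equation $Pu=u$. Let $\mathsf{e}(t)$ be its value on $u[t]$. If $\mathsf{e}(t)$ is small, Proposition \ref{prop:local} with $v=0$ gives $\|u\|_{X([t,t+1])}\la\mathsf{e}(t)$. Duhamel's formula and \eqref{lipschitz} then give $\mathsf{e}(t+1)\leq\mathsf{e}(t)+C\mathsf{e}(t)^3$. So $\mathsf{e}$ remains $O(\epsilon)$ for $c\epsilon^{-2}$ steps, and Lemma \ref{lem:linear} gives the $L^\infty$ bound. \qed

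\subsection{Proof of Theorem \ref{thm:inflation}}
Take $\gamma=\theta$ and $v_0=v$. Given $v_{i-1}$, apply Proposition \ref{prop:bubble} to it, and set $v_i=v_{i-1}+\psi_l$ with $l$ large. Lemma \ref{lem:linear} gives $\|\psi_l[T]\|_\cH\gtrsim\delta$. By weak convergence, the cross terms in the squared norms are as small as we wish. Hence we can arrange that
\begin{align*}
\|v_i[0]-v[0]\|_\cH^2&\leq\|v_{i-1}[0]-v[0]\|_\cH^2+2C_2^2T^{-1+2\theta},\\
\|v_i[T]\|_\cH^2&\geq\|v_{i-1}[T]\|_\cH^2+c_1\delta^2,
\end{align*}
where $c_1>0$ is absolute. The constants do not depend on $i$, since those of Proposition \ref{prop:bubble} do not depend on the background solution.

Take $u=v_M$ with $M=\lfloor\epsilon^2T^{1-2\theta}/2C_2^2\rfloor$. If $c$ is small enough, then $M\geq1$ and both norm bounds hold. At the last step $r_l\to0$ and $v_{M-1}(T,r_l)\to0$, which gives the final assertion. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
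Let $\delta$ be the constant of Theorem \ref{thm:inflation} for $\theta=\frac14$. For $j\geq3$, let $O_j$ be the set of data whose solution satisfies $\|u[t]\|_\cH>t^{1/2-1/j}$ at some time $t>j$ in its lifespan. Let $O_j'$ be the set of data whose solution satisfies $|u(t,r)|>\delta$ for some $t>j$ in its lifespan and some $r<1/j$. These sets are open by Proposition \ref{prop:local}.

Let $Z\subset\cH$ be the set of data whose solutions are global in the future, and let $O$ be any open set which meets $Z$. Then $O$ contains a ball of some radius $3\epsilon$ about a point of $Z$. For any $T$, Proposition \ref{prop:local} provides a smooth solution $v$ on $[0,T]$ with data within $\epsilon$ of that point. Apply Theorem \ref{thm:inflation} to $v$ with $T$ large. The choice $\theta=1/2j$ shows that $O$ meets $O_j$, and the choice $\theta=\frac14$ shows that $O$ meets $O_j'$.

It follows that $Z\setminus O_j$ and $Z\setminus O_j'$ are nowhere dense. The complement of the union of their closures is a dense $G_\delta$ set, by Baire's theorem. Each of its elements either lies outside $Z$ or belongs to every $O_j$ and $O_j'$, and in the latter case (1) and (2) hold. \qed

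\begin{remark}
The passage from instability near a dense set of solutions to unbounded orbits follows Hani \cite{Han14} and G\'erard--Grellier \cite{GG17}.
\end{remark}

\appendix

\section{An Auxiliary Lemma}\label{sec:aux}

We use the notation of Section \ref{sec:cascade}.

\begin{lemma}\label{lem:aux}
Let $M$ be a complex $d$-linear operator which commutes with translations and satisfies \eqref{multilinear}. Let $f_i=\e^{im_i\alpha\sigma}b_i$ be monomials of the form \eqref{monomial}, of orders $a_i>0$. Then
\[
M(f_1,\dots,f_d)-c_m\,f_1\cdots f_d\in\cA^{a_1+\dots+a_d+\gamma},
\]
where the constant $c_m$ is defined by $M(\e^{im_1\alpha\sigma},\dots,\e^{im_d\alpha\sigma})=c_m\e^{i(m_1+\dots+m_d)\alpha\sigma}$.
\end{lemma}

\begin{proof}
If $|\Re s_i|<1/4d$ for all $i$, translation invariance gives
\[
M(\e^{s_1\sigma},\dots,\e^{s_d\sigma})=c(s)\,\e^{(s_1+\dots+s_d)\sigma}.
\]
The function $c$ is holomorphic, by \eqref{multilinear} with $w_i=\e^{|\sigma|/4d}$. Differentiate this identity at $s=i\alpha m$. For polynomials $p_i$ of degree less than $\Lambda$ we obtain
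\begin{equation}\label{poly}
M(\e^{im_1\alpha\sigma}p_1,\dots,\e^{im_d\alpha\sigma}p_d)=\e^{i(m_1+\dots+m_d)\alpha\sigma}\sum_{0\leq l_i<\Lambda}\frac{\partial^lc(i\alpha m)}{l!}\prod_{i=1}^d\partial_\sigma^{l_i}p_i .
\end{equation}

Fix an integer $\Lambda\geq A/\gamma$. Given $\sigma_0$, let $\zeta_0=\tau+\sigma_0^{2n}$, and let $p_i$ be the Taylor polynomial of $b_i$ at $\sigma_0$ of degree $\Lambda-1$. We have $|\partial_\sigma^lb_i|\la\zeta^{-\gamma l}$ and $\zeta_0\la\zeta\langle\sigma-\sigma_0\rangle^{2n}$. Hence, uniformly in $\tau\geq1$ and $\sigma_0$,
\[
|b_i|+|p_i|\la\langle\sigma-\sigma_0\rangle^{\Lambda},\qquad|\partial_\sigma^l(b_i-p_i)|\la\zeta_0^{-A}\langle\sigma-\sigma_0\rangle^{2\Lambda}\quad(0\leq l\leq\Lambda).
\]
Apply \eqref{multilinear} with weights proportional to $\e^{|\sigma-\sigma_0|/4d}$. It shows that replacing each $p_i$ by $b_i$ on the left of \eqref{poly} causes an error $O(\zeta_0^{-A})$ in $L^2(\sigma_0-1,\sigma_0+1)$. The same is true on the right, by the pointwise bounds.

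Thus \eqref{poly} holds with $b_i$ in place of $p_i$, up to a negligible function. The term $l=0$ is $c_mf_1\cdots f_d$. Every other term contains a $\sigma$ derivative, so it lies in $\cP^{a_1+\dots+a_d+\gamma}$.
\end{proof}

\begin{thebibliography}{CKSTT10}
\small

\bibitem[BaG99]{BaG99} H. Bahouri and P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. 121 (1999).

\bibitem[BG24]{BG24} A. Biasi and P. G\'erard, \emph{Energy cascades and condensation via coherent dynamics in Hamiltonian systems}, arXiv:2412.03663.

\bibitem[BR11]{BR11} P. Bizo\'n and A. Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys. Rev. Lett. 107 (2011).

\bibitem[Car03]{Car03} R. Carles, \emph{Semi-classical Schr\"odinger equations with harmonic potential and nonlinear perturbation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).

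\bibitem[CKSTT10]{CKSTT10} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem[DZ16]{DZ16} P. D'Ancona and Q. Zhang, \emph{Global existence of small equivariant wave maps on rotationally symmetric manifolds}, Int. Math. Res. Not. (2016).

\bibitem[DM26]{DM26} R. Donninger and F. Moscatelli, \emph{Blowup stability of wave maps without symmetry}, arXiv:2601.19516.

\bibitem[GJT21]{GJT21} C. Gavrus, C. Jao and D. Tataru, \emph{Wave maps on $(1+2)$-dimensional curved spacetimes}, Anal. PDE 14 (2021).

\bibitem[Geb09]{Geb09} D.-A. Geba, \emph{A remark on the well-posedness theory for equations of wave maps type on variable, rough backgrounds} (2009); see also the account in \cite{GJT21}.

\bibitem[GG17]{GG17} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

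\bibitem[Han14]{Han14} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem[Ibr04]{Ibr04} S. Ibrahim, \emph{Geometric-optics for nonlinear concentrating waves in focusing and non-focusing two geometries}, Commun. Contemp. Math. 6 (2004).

\bibitem[KeM26]{KeM26} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes}, arXiv:2604.12118.

\bibitem[KM93]{KM93} S. Klainerman and M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993).

\bibitem[Kri03]{Kri03} J. Krieger, \emph{Global regularity of wave maps from $\R^{3+1}$ to surfaces}, Comm. Math. Phys. 238 (2003).

\bibitem[Lau11]{Lau11} C. Laurent, \emph{On stabilization and control for the critical Klein--Gordon equation on a 3-D compact manifold}, J. Funct. Anal. 260 (2011).

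\bibitem[Law12]{Law12} A. Lawrie, \emph{The Cauchy problem for wave maps on a curved background}, Calc. Var. Partial Differential Equations 45 (2012).

\bibitem[LOS18]{LOS18} A. Lawrie, S.-J. Oh and S. Shahshahani, \emph{The Cauchy problem for wave maps on hyperbolic space in dimensions $d\geq4$}, Int. Math. Res. Not. (2018).

\bibitem[Mos23]{Mos23} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--massless Vlasov system}, Invent. Math. 231 (2023).

\bibitem[Sha88]{Sha88} J. Shatah, \emph{Weak solutions and development of singularities of the $\mathrm{SU}(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988).

\bibitem[ST94]{ST94} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).

\bibitem[Tao01]{Tao01} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

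\bibitem[Tat01]{Tat01} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001).

\bibitem[Tat05]{Tat05} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).

\bibitem[Tau23]{Tau23} G. Taujanskas, \emph{Wave map null form estimates via Peter--Weyl theory}, arXiv preprint, July 2023.

\bibitem[YGL20]{YGL20} K. Yagdjian, A. Galstian and N. M. Luna-Rivera, \emph{Small data wave maps in cyclic spacetime}, arXiv:2002.02956.

\end{thebibliography}

\end{document}
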